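\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\wh}{\widehat}

\title{Acylindrical hyperbolicity of automorphism groups\\ of groups acting on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated acylindrically hyperbolic group which splits over a subgroup that is not acylindrically hyperbolic. We show that $\Aut(G)$ is acylindrically hyperbolic. The case of a splitting over a finite subgroup is a theorem of Genevois and Horbez.

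We also show that the hypothesis on the edge group cannot be removed: there is an $8$-generated acylindrically hyperbolic group, an amalgam of two free groups over a malnormal subgroup, whose automorphism group is not acylindrically hyperbolic. This answers a question of Genevois in the negative.
\end{abstract}

\tableofcontents

\section{Introduction}

A group is \emph{acylindrically hyperbolic}, in the sense of Osin \cite{Osi}, when it has a nonelementary acylindrical action on a hyperbolic space. Genevois asked whether this form of negative curvature always passes from a finitely generated group $G$ to its automorphism group \cite[Question~1.1]{Gen1}, and he showed that it does when $G$ is hyperbolic and one-ended. Genevois and Horbez then proved that $\Aut(G)$ is acylindrically hyperbolic whenever $G$ is finitely generated and has infinitely many ends \cite[Theorem~1.1]{GH}. By Stallings' theorem, their hypothesis says that $G$ is acylindrically hyperbolic and splits over a finite subgroup.

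Our first result replaces finite subgroups by a much larger class. We say that $G$ \emph{splits over} $C$ if it is an HNN extension over $C$, or an amalgam $A\ast_C B$ with $A\neq C\neq B$. An element of $G$ is \emph{generalised loxodromic} if it is loxodromic in some acylindrical action of $G$ on a hyperbolic space.

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated acylindrically hyperbolic group which splits over a subgroup $C$. If $C$ is not acylindrically hyperbolic, then $\Aut(G)$ is acylindrically hyperbolic.

More generally, the conclusion holds if $C$ is virtually cyclic or contains no generalised loxodromic element of $G$. In all these cases, $\Aut(G)$ acts on a quasi-tree in such a way that some inner automorphism is loxodromic and WPD.
\end{thm}

The group $C$ may for instance be amenable, a torsion group, a direct product of two infinite groups, or a group with infinite centre. It need not be finitely generated. Nothing is assumed about the vertex groups, and the splitting is not required to be canonical in any sense.

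Our second result shows that some hypothesis on $C$ is needed, even when the splitting is acylindrical. In particular, the answer to Genevois' question is negative.

\begin{thm}\label{thm:counter}
There exists an $8$-generated group $G$ with the following properties.
\begin{enumerate}
\item $G=A\ast_C B$, where $A$ and $B$ are nonabelian free groups and $C$ is proper and malnormal in both. In particular $G$ is acylindrically hyperbolic.
\item There are $\varphi,\psi\in\Aut(G)$ such that every element of $G$ is of the form
\[\varphi(v)\,v^{-1}\,\psi(w)\,w^{-1}\qquad\text{with } v,w\in G.\]
\item Every $\Aut(G)$-invariant homogeneous quasimorphism on $G$ is zero, and $\Aut(G)$ is not acylindrically hyperbolic.
\end{enumerate}
\end{thm}

Let us compare these statements with earlier work. Besides the cases already mentioned, a positive answer to Genevois' question was known for nonelementary relatively hyperbolic groups whose peripheral subgroups are finitely generated and not relatively hyperbolic \cite[Theorem~1.3]{GH}, and for graph products \cite{GM,Gen2}, \cite[Theorem~A.27]{EH}. It was obtained more recently for certain Artin groups with a separating vertex \cite{JMS}, for generalised Higman groups \cite{SV}, and for strongly rigid Coxeter groups \cite{Sor}. The general question is recorded as open in \cite{SV}.

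Theorem~\ref{thm:main} contains the main theorem of \cite{GH}, of which we give a new proof. It also applies to every acylindrically hyperbolic Artin group whose defining graph is separated by a subgraph of spherical type, the case of a single vertex being the one considered in \cite{JMS}. It overlaps with the other results above without containing them. The group of Theorem~\ref{thm:counter} is given by an infinite presentation, and we do not know whether there is a finitely presented counterexample.

Theorem~\ref{thm:main} has the following consequence for extensions, which generalises \cite[Corollary~1.4]{GH}.

\begin{cor}\label{cor:ext}
Let $G$ be as in Theorem~\ref{thm:main}, and let $\Gamma$ be a group containing $G$ as a normal subgroup. Then $\Gamma$ is acylindrically hyperbolic if and only if the centraliser of $G$ in $\Gamma$ is finite.
\end{cor}

It is not known whether acylindrical hyperbolicity passes to finite-index overgroups (see \cite{SV}). In the presence of a suitable splitting, it does.

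\begin{cor}\label{cor:virt}
Let $G$ be a finitely generated group. Assume that some finite-index subgroup of $G$ is acylindrically hyperbolic and splits over a subgroup which is not virtually acylindrically hyperbolic. Then $G$ and $\Aut(G)$ are acylindrically hyperbolic.
\end{cor}

\paragraph*{About the proofs.} Each edge of the Bass--Serre tree $T$ of the splitting cuts $G$ into two halves. Applying all automorphisms of $G$ gives an $\Aut(G)$-invariant system of walls. We call a segment of $T$ a \emph{barrier} if its stabiliser is finite and no wall of the system crosses both its first and its last edge. Barriers play the role that the persistence of long intersections has in \cite{GH}, and we show that a single barrier is enough to prove Theorem~\ref{thm:main}.

The argument borrows several ideas from cubical geometry: Sageev's construction \cite{Sag}, the strongly separated hyperplanes of Behrstock and Charney \cite{BC}, Hagen's proof that contact graphs are quasi-trees \cite{Hag}, and Genevois' use of strong separation to find WPD elements \cite{Gen3}. The new difficulties are that our system of walls need not be discrete, and that we have no a priori control on stabilisers in $\Aut(G)$. Both are handled by lining up translates of a barrier, by elements which generate $G$, along one segment of $T$. Barriers are then found by a corner argument when $G$ is one-ended, and by counting folds when it has infinitely many ends. No real trees or JSJ decompositions are used.

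For Theorem~\ref{thm:counter}, we let a free group $\Lambda$ of rank two act on a free group of rank eight. For every element $g$, we impose a relation $g=\varphi(v)v^{-1}\psi(w)w^{-1}$ together with all its $\Lambda$-translates. Imposing one long relation for each element is a familiar way of forcing boundedness properties, see for instance \cite{Mur}. The point here is that an acylindrical splitting survives, and this comes from a paradoxical decomposition of $\Lambda$.

\paragraph*{Organisation of the paper.} Section~\ref{sec:prelim} collects facts on trees and on acylindrical actions. The criterion in terms of barriers is proved in Section~\ref{sec:criterion}. Barriers are constructed in Section~\ref{sec:one} for one-ended groups and in Section~\ref{sec:inf} for infinitely-ended groups. Theorem~\ref{thm:main} and its corollaries are deduced in Section~\ref{sec:general}. Section~\ref{sec:counter} proves Theorem~\ref{thm:counter} and is independent of Sections~\ref{sec:criterion}--\ref{sec:general}.

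\section{Preliminaries}\label{sec:prelim}

\subsection{Half-trees and segments}

A \emph{$G$-tree} is a simplicial tree $T$ on which $G$ acts without inversions. We refer to \cite{CM} for the basic theory. We write $G_e$ for the stabiliser of an edge $e$, and $\|g\|_T$ for the translation length of $g$. The tree is \emph{irreducible} if $G$ preserves no vertex, no end and no line. In a minimal irreducible tree, every edge lies on the axis of a loxodromic element.

A \emph{half-tree} $U$ is the vertex set of one of the two components of the complement of an open edge. We denote this edge by $e(U)$ and the other half-tree by $U^*$. If $gU\subsetneq U$, then $g$ is loxodromic and its axis contains $e(U)$.

A \emph{segment} is a pair $\sigma=(U,V)$ of half-trees with $V\subseteq U$. We think of it as the oriented geodesic whose first edge is $e(U)$ and whose last edge is $e(V)$. Its stabiliser is $G_{e(U)}\cap G_{e(V)}$. It \emph{contains} the segment $(U',V')$ if $V\subseteq V'\subseteq U'\subseteq U$.

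\begin{lemma}\label{lem:tree}
Let $G$ be finitely generated, and let $T$ be a minimal irreducible $G$-tree.
\begin{enumerate}
\item For all half-trees $U,V$, there is $h\in G$ with $hV\subsetneq U$. Every half-tree contains two disjoint half-trees.
\item Given finitely many segments, there is a segment containing a translate of each.
\item For every segment $(U,V)$, the semigroup $\{h\in G\mid hU\subseteq V\}$ contains a finite generating set of $G$.
\item For every segment $\sigma$, there are a finite generating set $S$ of $G$ with $1\in S$, and a segment which contains $h\sigma$ for all $h\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose loxodromic elements $a,b$ such that the attracting end $a^+$ lies in $U$ and the repelling end $b^-$ lies in $V^*$. Choose $k\in G$ with $kb^+\neq a^-$. For $n$ large, the half-tree $kb^nV$ does not contain $a^-$, so $a^mkb^nV\subsetneq U$ for $m$ large. Since $T$ has a vertex of valence at least three, some half-tree contains two disjoint half-trees. By what we just proved, they all do.

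(2) If $hU'\subseteq V$, then $(U,hV')$ contains both $(U,V)$ and $h(U',V')$. Now use induction.

(3) Let $s\in G$. Every half-tree has at least two ends, so there are disjoint half-trees $U_1\subseteq U^*$ and $V_1\subseteq sV$. Choose $a,b\in G$ with $aU_1^*\subseteq V$ and $bU\subseteq s^{-1}V_1$. As $U\cup V_1\subseteq U_1^*$, the elements $a$, $b$ and $asb$ all send $U$ into $V$. It remains to let $s$ range over a finite generating set.

(4) Write $\sigma=(U,V)$, and let $t_1,\dots,t_k$ be generators given by (3). The elements $h_i=t_1\cdots t_i$, for $0\le i\le k$, generate $G$ and satisfy $h_{i+1}U\subseteq h_iV$. So $(U,h_kV)$ contains every $h_i\sigma$.
\end{proof}

\subsection{Acylindrical actions}

An isometric action of $G$ on a geodesic hyperbolic space $X$ is \emph{acylindrical} if for every $R$ there are $L(R)$ and $N(R)$ such that, whenever $d(x,y)>L(R)$, at most $N(R)$ elements move both $x$ and $y$ by at most $R$. For an arbitrary action, a loxodromic element $g$ is \emph{WPD} if, for some (equivalently, every) $x\in X$ and every $R$, there is $n$ such that only finitely many elements move both $x$ and $g^nx$ by at most $R$. We use the following standard facts.

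\begin{description}
\item[(A1)] A group acting acylindrically on a hyperbolic space has bounded orbits, or is virtually cyclic and contains a loxodromic element, or contains two independent loxodromic elements \cite[Theorem~1.1]{Osi}. In the last case the action is called \emph{nonelementary}.
\item[(A2)] If $g\in G$ is loxodromic and WPD for some action on a hyperbolic space, then $g$ is generalised loxodromic, and $G$ is virtually cyclic or acylindrically hyperbolic \cite[Theorems~1.2 and~1.4]{Osi}.
\item[(A3)] In a nonelementary acylindrical action, every infinite normal subgroup acts nonelementarily, and therefore has finite centraliser \cite[Sections~6 and~7]{Osi}.
\item[(A4)] A loxodromic element of a $G$-tree is WPD as soon as its axis contains a segment with finite stabiliser \cite[Corollary~4.3]{MO}.
\end{description}

\begin{de}
A subgroup of $G$ is \emph{universally elementary} if it is virtually cyclic (possibly finite) or contains no generalised loxodromic element of $G$.
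\end{de}

This class of subgroups is $\Aut(G)$-invariant. By (A1), it contains every subgroup which is not acylindrically hyperbolic.

\begin{lemma}\label{lem:irred}
Let $G$ be acylindrically hyperbolic, and let $T$ be the Bass--Serre tree of a splitting of $G$ over a universally elementary subgroup $C$. Then $T$ is minimal and irreducible, and some segment of $T$ has finite stabiliser.
\end{lemma}

\begin{proof}
By our definition of a splitting, $T$ is minimal and is not a point. Fix a nonelementary acylindrical action of $G$ on a hyperbolic space $X$. Suppose that $G$ preserves a line or an end of $T$, and let $N$ be the kernel of the action on the line, or of the Busemann homomorphism of the end. Then $G/N$ is virtually cyclic, so $N$ is infinite. Every finitely generated subgroup of $N$ fixes an edge. By (A3), a conjugate of $C$ contains two independent $X$-loxodromic elements, a contradiction.

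It remains to find $h$ such that $C\cap hCh^{-1}$ is finite. If $C$ has an orbit $Cx$ of finite diameter $R$, take $h$ with $d(x,hx)>L(R)$. Otherwise $C$ is virtually generated by an $X$-loxodromic element, and we take any $h$ which does not preserve the pair of its fixed points in $\partial X$.
\end{proof}

\section{A criterion for acylindrical hyperbolicity of $\Aut(G)$}\label{sec:criterion}

Throughout this section, $G$ is finitely generated and $T$ is a minimal irreducible $G$-tree.

\subsection{Half-spaces and barriers}

Call a subset of $G$ \emph{negligible} if it is covered by finitely many cosets of subgroups of infinite index. This notion is invariant under translations and automorphisms. By Neumann's lemma \cite{Neu}, $G$ itself is not negligible. Let $\mathcal B$ be the Boolean algebra of subsets of $G$ modulo negligible sets. We denote its order by $\le$ and complementation by $*$. The group $\Aut(G)$ acts on $\mathcal B$.

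For $\varphi\in\Aut(G)$, let $T^\varphi$ be a copy of $T$ on which $g$ acts as $\varphi^{-1}(g)$. We call these $G$-trees the \emph{twists} of $T$. For a set $U$ of vertices of a twist and a vertex $o$ of that twist, put
\[W_o(U)=\{h\in G\mid ho\in U\}.\]
We omit $o$ once a basepoint has been chosen. If $e$ is an edge and $o,o'$ are vertices, then
\begin{equation}\label{eq:cosets}
\{h\in G\mid e\subseteq[ho,ho']\}\ \text{ is a finite union of cosets } G_ek,
\end{equation}
because $h^{-1}e$ takes finitely many values on this set. Edge stabilisers have infinite index. So when $U$ is a half-tree, the class $\wh U\in\mathcal B$ of $W_o(U)$ does not depend on $o$. We call it a \emph{half-space}, and we let $\HH$ be the set of half-spaces coming from all twists of $T$.

The half-spaces of $T^\varphi$ are the images under $\varphi$ of those of $T$, so $\HH$ is $\Aut(G)$-invariant. Since $gW_o(U)g^{-1}=W_{go}(gU)$, the inner automorphism $\ad_g$ sends $\wh U$ to $\wh{gU}$. We always let $G$ act on $\HH$ through $\ad$. Half-spaces are nonzero: by Lemma~\ref{lem:tree}(1) there is $h$ with $U^*\subseteq hU$, and then $G=W(U)\cup hW(U)$.

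A \emph{wall} is a pair $\{\fh,\fh^*\}$ with $\fh\in\HH$. Two half-spaces $\fa,\fh$, or their walls, \emph{cross} if each of $\fa,\fa^*$ has nonzero intersection with each of $\fh,\fh^*$.

\begin{de}
A segment $(U,V)$ of $T$ is a \emph{barrier} if its stabiliser in $G$ is finite and no element of $\HH$ crosses both $\wh U$ and $\wh V$.
\end{de}

A half-space which crosses $\wh U$ and $\wh V$ crosses every $\fh$ with $\wh V\le\fh\le\wh U$. In particular, a segment containing a barrier is a barrier.

\begin{prop}\label{prop:criterion}
If $T$ contains a barrier, then $\Aut(G)$ acts on a quasi-tree in such a way that some inner automorphism is loxodromic and WPD. In particular, $\Aut(G)$ is acylindrically hyperbolic.
\end{prop}

The proof occupies the rest of the section. We fix a barrier $\sigma_0=(U_0,V_0)$.

\subsection{Orientations}

An \emph{orientation} is a subset $x\subseteq\HH$ which contains exactly one side of each wall, and such that $\fh\in x$ and $\fh\le\fa$ imply $\fa\in x$. Let $\MM$ be the set of orientations. It carries an action of $\Aut(G)$. It is nonempty, since every ultrafilter of $\mathcal B$ restricts to an orientation.

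A wall \emph{separates} $x$ and $y$ if they contain different sides of it. Put
\[I(x,y)=\{z\in\MM\mid x\cap y\subseteq z\}.\]
A wall which separates two points of $I(x,y)$ also separates $x$ and $y$. For $x\in\MM$ and $\fh\in\HH$, set
\[x^{\fh}=\{\fa\in\HH\mid\fa\ge\fh\}\cup\{\fa\in x\mid\fa^*\not\ge\fh\}.\]
Both sets in this union are upward closed, and as $\fh\ne0$ the union contains exactly one side of each wall. So $x^\fh$ is an orientation containing $\fh$. It has the following two properties.
\begin{description}
\item[(G1)] If $\fh\in y$, then $x^\fh\in I(x,y)$.
\item[(G2)] If $\fh^*\in x\cap y$, then every wall which separates $x^\fh$ and $y^\fh$ separates $x$ and $y$, and crosses $\fh$.
\end{description}
For (G1), note that $\fa,\fh\in y$ excludes $\fa^*\ge\fh$. In (G2), the wall has no side $\ge\fh$, so its orientation is the same in $x^\fh$ as in $x$, and the same in $y^\fh$ as in $y$. Thus it separates $x$ and $y$. It then has no side $\ge\fh^*$ either, so it crosses $\fh$.

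For $x\in\MM$, the half-trees $U$ of $T$ with $\wh U\in x$ intersect pairwise, and there is one for each edge. They are therefore the half-trees containing a certain vertex or end of $T$, which we denote by $\pi(x)$. The map $\pi$ is $G$-equivariant. It sends $I(x,y)$ into the closed geodesic $[\pi(x),\pi(y)]$, which is a single point if $\pi(x)=\pi(y)$. Let $\MM_T$ be the set of $x\in\MM$ such that $\pi(x)$ is a vertex. If $x,y\in\MM_T$, then $I(x,y)\subseteq\MM_T$.

\begin{claim}\label{cl:flip}
Let $U$ be a half-tree of $T$, and let $x,y\in\MM$ with $\wh U^*\in x$ and $\wh U\in y$. There are $x',y'\in I(x,y)\cap\MM_T$, with $\wh U^*\in x'$ and $\wh U\in y'$, which are separated by no other wall.
\end{claim}

\begin{proof}
Let $x'=y^{\wh U^*}$ and $y'=(x')^{\wh U}$. Both lie in $I(x,y)$ by (G1). Let $\fa\in y'\setminus x'$. Then $\fa\ge\wh U$, so $\fa\in y$. Hence $\fa^*\in x'\setminus y$, which gives $\fa^*\ge\wh U^*$. So $\fa=\wh U$.

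Consequently, all half-trees which contain $\pi(y')$ but not $\pi(x')$ define the same half-space. By Lemma~\ref{lem:tree}(1), every ray in $T$ passes through infinitely many vertices of valence at least three. If $\pi(x')$ or $\pi(y')$ were an end, the difference of two of these half-trees would therefore contain a half-tree. This is impossible, since half-spaces are nonzero.
\end{proof}

Applying the claim to $z^{\wh U^*}$ and $z^{\wh U}$, for any $z\in\MM$, shows that every half-space of $T$ belongs to some point of $\MM_T$.

Let $\tau=(U',V')$ be a segment of $T$ and let $\varphi\in\Aut(G)$. We say that \emph{$\varphi\tau$ separates} $x$ and $y$ if one of them contains $\varphi(\wh{U'})^*$ and the other contains $\varphi(\wh{V'})$. Equivalently, the walls of $\varphi(\wh{U'})$ and $\varphi(\wh{V'})$ both separate $x$ and $y$.

\begin{claim}\label{cl:gate}
The orientation $p=x^{\wh{V_0}}$ is the same for all $x\in\MM$ containing $\wh{U_0}^*$. If $\varphi\sigma_0$ separates two orientations $x$ and $y$, then $\varphi p\in I(x,y)$. Moreover $p\in\MM_T$.
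\end{claim}

\begin{proof}
Suppose that $x,x'$ contain $\wh{U_0}^*$, and that some wall separates $x^{\wh{V_0}}$ and $(x')^{\wh{V_0}}$. By (G2) it crosses $\wh{V_0}$, so both its sides meet $\wh{U_0}$. It also separates $x$ and $x'$, so both its sides meet $\wh{U_0}^*$. This contradicts the fact that $\sigma_0$ is a barrier. The second assertion follows from (G1). The third follows because $\sigma_0$ separates two points of $\MM_T$.
\end{proof}

By Lemma~\ref{lem:tree}(4), we can fix a finite generating set $S\ni1$ and a segment $\sigma=(U,V)$ which contains $h\sigma_0$ for all $h\in S$. After replacing $V$ by one of two disjoint half-trees inside it, we have $\wh V\ne\wh U$. The next claim says that the images of $\sigma$ under all automorphisms can be seen in the single tree $T$.

\begin{claim}\label{cl:progress}
If $\varphi\sigma$ separates $x$ and $y$ for some $\varphi\in\Aut(G)$, then $\pi(x)\neq\pi(y)$.
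\end{claim}

\begin{proof}
By Claim~\ref{cl:gate}, the set $I(x,y)$ contains $\varphi(hp)=\varphi(h)\,\varphi p$ for all $h\in S$. If $\pi(x)=\pi(y)$, all these points have the same image under $\pi$. As $1\in S$, the vertex or end $\pi(\varphi p)$ is then fixed by $\varphi(S)$, hence by $G$. This contradicts irreducibility.
\end{proof}

\subsection{The quasi-tree}

Make $\MM$ into a graph by joining two distinct orientations whenever no $\varphi\sigma$, with $\varphi\in\Aut(G)$, separates them. The group $\Aut(G)$ acts on this graph, and we write $d$ for the distance in it. If $d(x,y)\le1$ and every wall separating $z$ and $z'$ separates $x$ and $y$, then $d(z,z')\le1$.

\begin{claim}
The set $\MM_T$ lies in one connected component $Y$ of the graph, and $Y$ is $\Aut(G)$-invariant.
\end{claim}

\begin{proof}
We connect $x,y\in\MM_T$ by induction on $d_T(\pi(x),\pi(y))$. If this distance is zero, then $d(x,y)\le1$ by Claim~\ref{cl:progress}. Otherwise, apply Claim~\ref{cl:flip} to an edge between $\pi(x)$ and $\pi(y)$. The resulting points $x',y'$ are adjacent, because $\sigma$ involves two distinct walls. The induction hypothesis applies to the pairs $(x,x')$ and $(y',y)$.

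Now let $\varphi\in\Aut(G)$, and choose $x,y\in\MM_T$ separated by $\sigma$. Claim~\ref{cl:progress} gives $\pi(\varphi x)\ne\pi(\varphi y)$. By Claim~\ref{cl:flip}, the set $I(\varphi x,\varphi y)\subseteq\varphi\MM_T$ meets $\MM_T$. Hence $\varphi Y=Y$.
\end{proof}

\begin{claim}\label{cl:quasitree}
The graph $Y$ is a quasi-tree. If $\varphi\sigma_0$ separates two vertices $x,y$ of $Y$, then every path from $x$ to $y$ has a vertex at distance at most $2$ from $\varphi p$.
\end{claim}

\begin{proof}
Let $\fh\in\HH$, let $x$ contain $\fh^*$, and let $z,z'$ be adjacent vertices with $\fh^*\in z$ and $\fh\in z'$. By (G1), we have $d(z,z^\fh)\le1$. By (G2), all walls separating $z^\fh$ and $x^\fh$ cross $\fh$. Since $\sigma$ is a barrier, this gives $d(z^\fh,x^\fh)\le1$. Therefore
\begin{equation}\label{eq:bottle}
d(z,x^\fh)\le2.
\end{equation}
Taking $\fh=\varphi(\wh{V_0})$ proves the second assertion.

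Let $x,y$ be any two vertices of $Y$. For $z\in\MM$, let $m(z)$ be the set of half-spaces which belong to at least two of $x,y,z$. This is an orientation in $I(x,y)$. The map $m$ fixes $x$ and $y$, and a wall separating $m(z)$ and $m(z')$ separates $z$ and $z'$. So $m$ does not increase distances, and there is a geodesic $\gamma$ from $x$ to $y$ whose vertices lie in $I(x,y)$.

The endpoints of an edge of $\gamma$ are separated by a wall which separates $x$ and $y$. Every path from $x$ to $y$ has an edge whose endpoints are separated by the same wall. By \eqref{eq:bottle}, every point of $\gamma$ is thus within distance $5$ of every path from $x$ to $y$. Manning's bottleneck criterion \cite[Theorem~4.6]{Man} shows that $Y$ is a quasi-tree.
\end{proof}

\subsection{A WPD inner automorphism}

\begin{claim}\label{cl:wpd}
Let $H$ be either $G$ or $\Aut(G)$. Let $\tau=(U',V')$ be a segment containing $\sigma$, and let $b\in G$ satisfy $bU'\subseteq V'$. Assume that, for all $x,y\in\MM_T$, there are only finitely many $\varphi\in H$ such that $\varphi\tau$ separates $x$ and $y$. Then $b$ (respectively $\ad_b$) is loxodromic and WPD for the action of $H$ on $Y$.
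\end{claim}

\begin{proof}
For $x\in\MM$, let $\ell(x)=\sup\{n\in\mathbb Z\mid b^n\wh{U'}\in x\}\in\mathbb Z\cup\{\pm\infty\}$. This is finite on $\MM_T$, because $bU'\subsetneq U'$. If $\ell(x)<n<\ell(y)$, then $b^n\tau$ separates $x$ and $y$, so they are not adjacent. Hence $\ell$ is finite and $1$-Lipschitz on the vertices of $Y$. Since $\ell(bx)=\ell(x)+1$, the element $b$ is loxodromic.

Fix $z\in\MM_T$ with $\ell(z)=0$ and an integer $R\ge0$. Put $x=b^{-R-1}z$ and $y=b^{R+1}z$. If $\varphi\in H$ moves $x$ and $y$ by at most $R$, then $\ell(\varphi^{-1}x)<0<\ell(\varphi^{-1}y)$, so $\varphi\tau$ separates $x$ and $y$. By assumption there are finitely many such $\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
We apply Claim~\ref{cl:wpd} twice. First take $H=G$, $\tau=\sigma$, and an element $a$ with $aU\subseteq V$. If $k\in G$ and $k\sigma$ separates $x,y\in\MM_T$, then $k\sigma$ lies in the finite geodesic $[\pi(x),\pi(y)]$. As $\sigma$ has finite stabiliser, there are finitely many such $k$. So $a$ is WPD for the action of $G$ on $Y$. We can therefore choose $n\ge1$ such that, with $p'=a^np$, the set
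\[F=\{k\in G\mid d(p,kp)\le8\text{ and }d(p',kp')\le8\}\]
is finite.

The segment $(U,a^nV)$ contains $\sigma$ and $a^n\sigma$. By Lemma~\ref{lem:tree}(4), there are a finite generating set $S'\ni1$ and a segment $\tau$ containing $h(U,a^nV)$ for all $h\in S'$. We check the assumption of Claim~\ref{cl:wpd} for $\tau$ and $H=\Aut(G)$.

Let $x,y\in\MM_T$, fix a path $\gamma$ between them in $Y$, and put $Z=S'\cdot\{p,p'\}$. Suppose that $\varphi\tau$ separates $x$ and $y$. By Claim~\ref{cl:quasitree}, there is a map $f_\varphi$ from $Z$ to the vertex set of $\gamma$ such that $d(\varphi z,f_\varphi(z))\le2$ for all $z\in Z$. There are finitely many maps between these two sets. If $f_\varphi=f_\psi$, then $\theta=\psi^{-1}\varphi$ moves each point of $Z$ by at most $4$. For $h\in S'$ and $q\in\{p,p'\}$, we get
\[d(\theta(h)q,hq)=d(\theta h\theta^{-1}q,hq)\le d(\theta^{-1}q,q)+d(\theta hq,hq)\le8.\]
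Thus $\theta(h)\in hF$ for all $h\in S'$. As $S'$ generates $G$, this leaves finitely many possibilities for $\theta$, and the assumption holds.

So some inner automorphism is loxodromic and WPD for the action of $\Aut(G)$ on $Y$. Since $T$ is irreducible, $G$ contains a nonabelian free group, and so does $\Inn(G)$. By (A2), the group $\Aut(G)$ is acylindrically hyperbolic.
\end{proof}

\section{Barriers: the one-ended case}\label{sec:one}

In this section, $G$ is finitely generated, one-ended and acylindrically hyperbolic, and $T$ is the Bass--Serre tree of a splitting over a universally elementary subgroup $C$. The group $C$ is then infinite.

We fix a locally finite Cayley graph of $G$, with edges $(h,hs)$. The \emph{coboundary} of a subset of $G$ is the set of edges with exactly one endpoint in it. A subset with finite coboundary is finite or cofinite. By \eqref{eq:cosets}, if $U$ is a half-tree of a twist of $T$, then the endpoints of the edges in the coboundary of $W(U)$ lie in finitely many cosets $G_{e(U)}k$.

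\subsection{Corners}

The following arguments are in the spirit of the work of Scott and Swarup on crossings of almost invariant sets \cite{SS}. Let $D$ be a subgroup of $G$, and let $T'$ be a twist of $T$. We say that $D$ \emph{avoids} a set $R$ of vertices of $T'$ if, for every vertex $x$, only finitely many $d\in D$ satisfy $dx\in R$. In this case every coset $Dk$ has finite intersection with $W(R)$. We say that $D$ \emph{touches} an edge $e$ of $T'$ if $D\cap G_e$ is infinite, or if $e$ lies on the axis of a loxodromic element of $D$.

\begin{lemma}\label{lem:avoid}
If $D$ does not touch $e=e(U)$, then $D$ avoids $U$ or $U^*$.
\end{lemma}

\begin{proof}
Suppose that there are $d_1,d_2\in D$ such that $d_1e$ has both endpoints in $U$ and $d_2e$ has both endpoints in $U^*$. As $e$ lies on no axis of an element of $D$, we have neither $d_1U\subsetneq U$ nor $d_2U^*\subsetneq U^*$. Hence $d_1U^*\subsetneq U\subsetneq d_2U^*$. But then $d_1d_2^{-1}$ is loxodromic and its axis contains $e$, a contradiction.

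So we may assume that no edge of $De$ has both endpoints in $U$. If $dx\in U$, then $d^{-1}e$ lies in the finite subtree spanned by $e$ and $x$. Since $D\cap G_e$ is finite, there are finitely many such $d$.
\end{proof}

\begin{lemma}\label{lem:corner}
Let $U,U'$ be half-trees in two twists of $T$, with edges $e,e'$. If $G_e$ avoids $U'$ and $G_{e'}$ avoids $U$, then $W(U)\cap W(U')$ is finite. Consequently, if $\wh U$ and $\wh{U'}$ cross, then $G_e$ touches $e'$ or $G_{e'}$ touches $e$.
\end{lemma}

\begin{proof}
An edge in the coboundary of $W(U)\cap W(U')$ has an endpoint in this set, and this endpoint lies in one of finitely many cosets of $G_e$ or $G_{e'}$. By hypothesis there are finitely many such points. So the coboundary is finite. The complement contains the infinite set $W(U^*)$, so $W(U)\cap W(U')$ is finite. The last assertion follows from Lemma~\ref{lem:avoid}.
\end{proof}

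\subsection{Edge groups without generalised loxodromic elements}

\begin{prop}\label{prop:elliptic}
If $C$ contains no generalised loxodromic element of $G$, then $T$ contains a barrier.
\end{prop}

\begin{proof}
Fix a nonelementary acylindrical action of $G$ on a hyperbolic space $X$, with acylindricity function $L$, which we take nondecreasing and such that $L(R)\ge R$. Let $e$ be an edge of a twist of $T$. By (A1), the group $G_e$ has bounded orbits in $X$. Taking a quasi-centre of an orbit \cite[Lemma~III.$\Gamma$.3.3]{BH}, we find $x_e\in X$ such that $G_ex_e$ has diameter at most $r$, where $r$ depends only on $X$. Let $M=L(L(r))$.

We claim that $d(x_e,x_{e'})\le M$ whenever $G_e$ touches $e'$. This is clear if $G_e\cap G_{e'}$ is infinite. Otherwise $e'$ lies on the axis of some $g\in G_e$. As $g$ is not generalised loxodromic, (A2) and (A4) show that $G_{e'}\cap g^nG_{e'}g^{-n}$ is infinite for all $n$. Hence $d(x_{e'},g^nx_{e'})\le L(r)$ for all $n$. The infinite group $\langle g\rangle$ thus moves both $x_e$ and $x_{e'}$ by at most $L(r)$, which proves the claim.

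Take an edge $e_1$ of $T$ and $h\in G$ with $d(x_{e_1},hx_{e_1})>3M$, and put $e_2=he_1$. The infinite group $G_{e_2}$ moves $x_{e_2}$ and $hx_{e_1}$ by at most $r$, so $d(x_{e_1},x_{e_2})>2M$. In particular $G_{e_1}\cap G_{e_2}$ is finite. By Lemma~\ref{lem:corner} and the claim, no wall crosses the walls of both $e_1$ and $e_2$. So the segment from $e_1$ to $e_2$ is a barrier.
\end{proof}

\subsection{Two-ended edge groups}

We now assume that $C$ is two-ended. The example to keep in mind is a surface cut along a simple closed curve. There, a barrier is a path that no simple closed curve can follow.

A two-ended group acting on a tree either fixes a vertex, or acts properly on a line. In the second case, this line is the axis of all its infinite-order elements, and we call it the axis of the group. For edges $e,e'$ in twists of $T$, write $e\pitchfork e'$ if $G_e$ has an axis in the tree containing $e'$, and this axis contains $e'$. The following symmetry is a form of an observation of Rips and Sela \cite{RS}.

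\begin{lemma}\label{lem:sym}
If $e\pitchfork e'$, then $e'\pitchfork e$.
\end{lemma}

\begin{proof}
Let $c\in G_e$ have infinite order, and let $U'$ be the side of $e'$ with $cU'\subsetneq U'$. The group $G_e\cap G_{e'}$ is finite. If $e'\pitchfork e$ fails, then by Lemma~\ref{lem:avoid} the group $G_{e'}$ avoids a side $U$ of $e$. Since $cU=U$, so does $G_{ce'}$. Also $G_e$ avoids $U'\setminus cU'$, which is a fundamental domain for the action of $\langle c\rangle$ on the vertices.

As in Lemma~\ref{lem:corner}, the set $\Sigma=W(U)\cap W(U'\setminus cU')$ therefore has finite coboundary and infinite complement, so it is finite. Then $W(U)=\langle c\rangle\Sigma$ is negligible, a contradiction.
\end{proof}

The next lemma says that two walls running through the same long segment of $T$ agree along it.

\begin{lemma}\label{lem:agree}
Let $U_1,U_2$ be disjoint half-trees of $T$, with edges $e_1,e_2$ such that $G_{e_1}\cap G_{e_2}$ is finite. Let $R$ be the complement of $U_1\cup U_2$. Let $f,f'$ be edges of twists of $T$ with $f\pitchfork e_i$ and $f'\pitchfork e_i$ for $i=1,2$. Let $W_f,W_{f'}\subseteq G$ be the sets defined by a side of $f$ and a side of $f'$, for any choice of basepoints. Then the function
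\[\delta=\mathbf 1_{W_f}+\mathbf 1_{W_{f'}}\colon G\to\mathbb Z/2\mathbb Z\]
is constant on a cofinite subset of $W(R)$.
\end{lemma}

\begin{proof}
Let $c_i\in G_{e_i}$ have infinite order. By Lemma~\ref{lem:sym}, the edge $f$ lies on the axis of $c_i$. So for every $k\in G$, the sequence $\mathbf 1_{W_f}(c_i^nk)$ has two different limits as $n\to\pm\infty$, and they do not depend on $k$. The same holds for $f'$. Hence there is $\varepsilon_i\in\mathbb Z/2\mathbb Z$ such that, on each coset $\langle c_i\rangle k$, we have $\delta=\varepsilon_i$ outside a finite set.

Define $\chi\colon G\to\mathbb Z/2\mathbb Z$ to be $\varepsilon_i$ on $W(U_i)$ and $\delta$ on $W(R)$. We show that $\chi$ changes value along finitely many edges of the Cayley graph.
\begin{itemize}
\item The groups $G_f$ and $G_{f'}$ avoid $R$, since $R$ has bounded projection to their axes in $T$. So $\delta$ changes value along finitely many edges inside $W(R)$.
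\item The edges between $W(U_i)$ and $W(R)$ have their endpoints in finitely many cosets $\langle c_i\rangle k$. By the choice of $\varepsilon_i$, the function $\chi$ changes value along finitely many of them.
\item The edges between $W(U_1)$ and $W(U_2)$ have their endpoints in finitely many sets of the form $G_{e_1}k_1\cap G_{e_2}k_2$, and these sets are finite.
\end{itemize}
Since $G$ is one-ended, $\chi$ is constant outside a finite set.
\end{proof}

\begin{prop}\label{prop:twoended}
If $C$ is two-ended, then $T$ contains a barrier.
\end{prop}

\begin{proof}
Call a line of $T$ \emph{simple} if it is the axis of $G_f$ for some edge $f$ of a twist of $T$. We first show that it suffices to find a segment $\sigma$ which lies in no simple line. By Lemmas~\ref{lem:irred} and~\ref{lem:tree}(2), we may extend $\sigma$ so that its stabiliser is finite. Suppose that the wall of an edge $f$ crosses the walls of both extremal edges of $\sigma$. By Lemmas~\ref{lem:corner} and~\ref{lem:sym}, the group $G_f$ touches both edges. If $G_f$ has an axis in $T$, then its intersection with each edge group of $T$ is finite, so the axis contains $\sigma$. If it has no axis, then both edges are fixed by finite-index subgroups of $G_f$, so $\sigma$ has infinite stabiliser. Both cases are excluded, so $\sigma$ is a barrier.

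Assume now, for a contradiction, that every segment lies in a simple line. Choose edges $e,v$ of $T$ with $G_e\cap G_v$ finite, and an edge $f$ of a twist $T_f$ such that the axis $\ell\subseteq T$ of $G_f$ contains $e$ and $v$. Let $c\in G_e$ have infinite order. By Lemma~\ref{lem:sym}, there is a side $U_f$ of $f$ with $cU_f\subsetneq U_f$. Put $W_f=W(U_f)$.

\medskip\noindent\emph{Step 1: there are disjoint half-trees $V_+,V_-$ of $T$, both disjoint from $\ell$, such that $W(V_+)\setminus W_f$ and $W(V_-)\cap W_f$ are finite.}

Let $V$ be the side of $v$ which does not contain $e$. The edges $c^nv$ are pairwise distinct and are all at the same distance from $e$. So the half-trees $c^nV$ are pairwise disjoint, and for $|n|$ large the edge $c^nv$ is not on $\ell$ and $c^nV$ is disjoint from $\ell$.

Let $\Xi\subseteq T_f$ be the axis of $G_v$, or a vertex fixed by $G_v$. By Lemma~\ref{lem:sym}, the subtree $c^n\Xi$ does not contain $f$ when $|n|$ is large. Since $c$ translates through $f$ towards $U_f$, we get $c^n\Xi\subseteq U_f$ and $c^{-n}\Xi\subseteq U_f^*$ for $n$ large. Fix such an $n$, and put $V_\pm=c^{\pm n}V$.

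The group $G_f$ avoids $V_+$, because $V_+$ projects to a single point of $\ell$. The group $G_{c^nv}$ does not touch $f$: the edge $f$ is not in $c^n\Xi$, and $G_f$ has finite intersection with every edge group of $T$. So $G_{c^nv}$ avoids a side of $f$. This side is $U_f^*$, because $G_{c^nv}$ is infinite and preserves $c^n\Xi\subseteq U_f$. By Lemma~\ref{lem:corner}, the set $W(V_+)\setminus W_f$ is finite. The argument for $V_-$ is symmetric.

\medskip\noindent\emph{Step 2: the contradiction.}

Choose edges $e_1,e_2$ of $\ell$, far out in the two directions, and let $U_1,U_2$ be their outer sides. We can arrange that the complement $R$ of $U_1\cup U_2$ contains $e$, $v$, $V_+$ and $V_-$. Then $G_{e_1}\cap G_{e_2}$ is finite. By Lemma~\ref{lem:tree}(2) and our assumption, there are $h\in G$ and an edge $f'$ of a twist $T_{f'}$ such that the axis of $G_{f'}$ in $T$ contains $e_1$, $e_2$, $e(hV_+)$ and $e(hV_-)$.

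Let $g\in h^{-1}G_{f'}h$ have infinite order. Its axis in $T$ has one end in $V_+$ and one in $V_-$. By Step~1, infinitely many powers of $g$ lie in $W(R)\cap W_f$, and infinitely many lie in $W(R)\setminus W_f$. On the other hand, $g$ fixes a vertex of $T_{f'}$. If we use this vertex as the basepoint defining $W_{f'}$, then $\mathbf 1_{W_{f'}}$ is constant on $\langle g\rangle$. So $\mathbf 1_{W_f}+\mathbf 1_{W_{f'}}$ takes both values infinitely often on $W(R)$. This contradicts Lemma~\ref{lem:agree}.
\end{proof}

\section{Barriers: the infinitely-ended case}\label{sec:inf}

For infinitely-ended groups, the acylindrical hyperbolicity of $\Aut(G)$ is the theorem of Genevois and Horbez. We show that barriers exist in this case too. The first lemma adapts the bounded backtracking estimate of \cite[Lemma~5.3]{GH}, which goes back to \cite{BFH}. The difference is that we fold a Cayley graph instead of a tree, which makes accessibility unnecessary.

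\begin{lemma}\label{lem:fold}
Let $S$ be a finite generating set of $G$. Let $T'$ be a $G$-tree with one orbit of edges and with edge stabilisers of finite order $\kappa$. Let $o'$ be a vertex of $T'$, and put $m=\kappa\sum_{s\in S}d(o',so')$. Then any $h,h'\in G$ are joined in the Cayley graph of $(G,S)$ by a path all of whose vertices $k$ satisfy $d(ko',[ho',h'o'])\le m$.
\end{lemma}

\begin{proof}
Map the Cayley graph, with edge set $G\times S$, to $T'$ by sending the edge from $k$ to $ks$ onto $[ko',kso']$. Collapse the edges which are sent to points, and subdivide the others. We get a connected $G$-graph $\Gamma_0$ with an equivariant map to $T'$ sending edges to edges. Each edge of $T'$ has exactly $m$ preimages.

If $\Gamma_j\to T'$ is not locally injective, choose two distinct edges with the same origin and the same image, and identify them equivariantly to obtain $\Gamma_{j+1}$. This decreases the number of preimages of each edge. So for some $j\le m$, the map $\Gamma_j\to T'$ is locally injective. A reduced path in this graph between the images of $h$ and $h'$ is mapped onto $[ho',h'o']$.

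Two vertices of $\Gamma_i$ with the same image in $\Gamma_{i+1}$ are joined by a chain of folded pairs of edges. The image of this chain in $T'$ stays within distance $1$ of the image of the two vertices. By inserting such chains, we can lift any path of $\Gamma_{i+1}$ to a path of $\Gamma_i$, joining prescribed lifts of its endpoints, whose image in $T'$ lies in the $1$-neighbourhood of the previous image. Doing this $j$ times and reinserting collapsed edges gives the required path.
\end{proof}

\begin{prop}\label{prop:finite}
Let $G$ be finitely generated and acylindrically hyperbolic, and let $T$ be the Bass--Serre tree of a splitting over a finite subgroup. Then $T$ contains a barrier.
\end{prop}

\begin{proof}
Let $\kappa$ be the order of the edge groups, and fix a half-tree $U$ and a basepoint in $T$. By Lemmas~\ref{lem:irred} and~\ref{lem:tree}(3), there is a finite generating set $S$ with $sU\subsetneq U$ for all $s\in S$. Let $\tilde S=S\cup\{ss'\mid s,s'\in S\}$. By \eqref{eq:cosets}, the coboundary of $W(U)$ in the Cayley graph of $(G,S)$ is contained in a ball about $1$, of radius $\rho$ say. Put $K=3\rho+3\kappa|S|$ and fix $N>2K$. Let $\sigma$ be a segment which contains a translate of $(U,g^NU)$ for every $g\in\tilde S$. We show that $\sigma$ is a barrier.

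Let $T'$ be a twist of $T$, and let $\mu=\max_{g\in\tilde S}\|g\|_{T'}$. Recall that the characteristic set of an element is its axis or its fixed subtree. If the characteristic sets of $s,s'\in S$ are at distance $D>0$, then $\|ss'\|_{T'}=\|s\|_{T'}+\|s'\|_{T'}+2D$, see \cite{CM}. So the $\mu$-neighbourhoods of the characteristic sets of the elements of $S$ intersect pairwise. By Helly's property, they have a common vertex $o'$. Then $d(o',so')\le3\mu$ for all $s\in S$, and in particular $\mu>0$.

Let $e'$ be an edge of $T'$ whose wall crosses $\wh U$, and let $U'$ be its side not containing $o'$. There are $h\in W(U)$ and $h'\notin W(U)$ with $ho',h'o'\in U'$. The path from $h$ to $h'$ given by Lemma~\ref{lem:fold} meets the coboundary of $W(U)$. So it has a vertex $k$ of word length at most $\rho$, and
\[d(o',U')\le d(o',ko')+d(ko',U')\le3\rho\mu+3\kappa|S|\mu=K\mu.\]
Thus $e'$ lies in the ball of radius $K\mu$ about $o'$.

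Now suppose that a wall of $T'$ crosses the walls of both extremal edges of $\sigma$. Choose $g\in\tilde S$ with $\|g\|_{T'}=\mu$. After translating, we find an edge $e'$ of $T'$ whose wall crosses both $\wh U$ and $g^N\wh U$. Then $e'$ is within $K\mu$ of both $o'$ and $g^No'$. Hence $N\mu\le d(o',g^No')\le2K\mu$, contradicting the choice of $N$.
\end{proof}

\section{The general case}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In each case of the statement, $C$ is universally elementary. Since $G$ is not virtually cyclic, it has one or infinitely many ends. If it has infinitely many, Stallings' theorem \cite{Sta1} allows us to replace the given splitting by a splitting over a finite subgroup. By Lemma~\ref{lem:irred}, the Bass--Serre tree is minimal and irreducible. It contains a barrier by Proposition~\ref{prop:elliptic}, \ref{prop:twoended} or~\ref{prop:finite}. Proposition~\ref{prop:criterion} completes the proof.
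\end{proof}

We record a consequence. Let $G$ be as in Theorem~\ref{thm:main}, and let $\Gamma\to\Aut(G)$ be a homomorphism with finite kernel whose image contains $\Inn(G)$. Then $\Gamma$ acts on the quasi-tree with a loxodromic WPD element, so it is acylindrically hyperbolic by (A2).

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
The centraliser of $G$ is the kernel of the conjugation map $\Gamma\to\Aut(G)$. If it is finite, the above observation applies. The converse follows from (A3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:virt}]
Let $G_0$ be the given finite-index subgroup and $C$ its edge group. Choose a characteristic finite-index subgroup $G_1$ of $G$ contained in $G_0$. Then $G_1$ is finitely generated and acylindrically hyperbolic. It fixes no point of the Bass--Serre tree of $G_0$, so it splits over a finite-index subgroup of a conjugate of $C$. Hence Theorem~\ref{thm:main} applies to $G_1$.

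As $G_1$ has finite centre, its centraliser $Z$ in $G$ is finite. If $\varphi\in\Aut(G)$ is the identity on $G_1$, then $h^{-1}\varphi(h)\in Z$ for all $h\in G$. As $G$ is finitely generated, there are finitely many such $\varphi$. So the maps $G\to\Aut(G_1)$ and $\Aut(G)\to\Aut(G_1)$ have finite kernels. Their images contain $\Inn(G_1)$, and the observation applies to both.
\end{proof}

\section{A counterexample for arbitrary edge groups}\label{sec:counter}

This section is devoted to Theorem~\ref{thm:counter}. A subgroup $H$ of a group $K$ is \emph{malnormal} if $H\cap kHk^{-1}=\{1\}$ for all $k\in K\setminus H$.

\subsection{An invariant supply of letters}

Let $\Lambda$ be the free group on $\alpha,\beta$, and let $P=\Lambda\ast\langle s\rangle\ast\langle t\rangle$ be free of rank four. For $\lambda\in\Lambda$, let $\theta_\lambda$ be the automorphism of $P$ which fixes $\alpha,\beta,t$ and sends $s$ to $s\lambda$. Then $\theta_\lambda\theta_\mu=\theta_{\lambda\mu}$. For $n\ge1$ and $\lambda\in\Lambda$, put
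\[e_{n,\lambda}=s\lambda t^{3n+1}\,s\lambda t^{3n+2}\,s\lambda t^{3n+3},\]
so that $\theta_\mu(e_{n,\lambda})=e_{n,\mu\lambda}$.

\begin{lemma}\label{lem:letters}
The elements $e_{n,\lambda}$ freely generate a proper malnormal subgroup $E$ of $P$.
\end{lemma}

\begin{proof}
Call the subword $s\lambda t^{3n+2}s$ the \emph{marker} of $e_{n,\lambda}$. A common prefix of two distinct words $e_{n,\lambda}$ does not reach the second $s$, and a common suffix does not reach the third $s$. There is no cancellation in a product of two such words. So when a reduced word in the $e_{n,\lambda}$ is reduced in $P$, the marker of each factor survives. This shows that the $e_{n,\lambda}$ form a basis of $E$, and that $t\notin E$.

In the resulting word, consider two successive occurrences of $s^{\pm1}$ which are both positive. They are the first and second $s$ of a positive factor, or its second and third $s$, or its third $s$ and the first $s$ of the next factor. The exponent of $t$ between them is respectively $1$, $2$ or $0$ modulo $3$. So a subword $s\lambda t^{3n+2}s$ occurs only as the marker of a factor $e_{n,\lambda}$.

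It follows that, for $u\in E\setminus\{1\}$, the axis of $u$ in the Cayley tree of $P$ contains a path labelled by a marker, in one of its two directions. Moreover, every path in this axis labelled by $s\lambda t^{3n+2}s$ starts at a vertex of the coset $Es\lambda t^{3n+1}$. Suppose that $h^{-1}uh\in E$, and let $x$ be the initial vertex of such a path. The same statement for $h^{-1}uh$ shows that $h^{-1}x$ lies in the same right coset of $E$ as $x$. Hence $h\in E$.
\end{proof}

From now on, we call the elements $e_{n,\lambda}$ \emph{letters}, and we set $\hgt(e_{n,\lambda})=n$. Let $Q=P\ast F$, where $F$ is a free group. For $a\in E\setminus\{1\}$, the \emph{height} $\hgt(a)$ is the largest height of a letter in its reduced expression. All other elements of $Q$ have height $0$. The automorphisms $\theta_\lambda$ preserve the height on $P$.

\begin{lemma}\label{lem:malnormal}
Let $I_0,I_1$ be disjoint sets of letters. For each $p\in I_1$, let $a_p\in Q$ satisfy $\hgt(a_p)<\hgt(p)$. Let $A$ be the free product of $Q$ with the free group on symbols $z_p$, $p\in I_1$. Then the elements
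\[p\quad(p\in I_0),\qquad z_p\quad(p\in I_1),\qquad p^{-1}z_pa_p\quad(p\in I_1)\]
freely generate a proper malnormal subgroup of $A$.
\end{lemma}

\begin{proof}
Let $J$ be the smallest set of letters which contains $I_0$ and contains every $p\in I_1$ with $a_p\in\langle J\rangle$. Put $E_0=\langle J\rangle$. For $p\in I_1$, we have $p\in J$ if and only if $a_p\in E_0$. In that case, $a_p$ is a word in letters of $J$ of height less than $\hgt(p)$. By induction on the height, replacing $p^{-1}z_pa_p$ by $p$ for all $p\in J\cap I_1$ is an invertible change of basis. So it is enough to prove the lemma for the family
\[p\quad(p\in J),\qquad z_p\quad(p\in I_1),\qquad p^{-1}z_pa_p\quad(p\in I_1\setminus J).\]
Let $H$ be the subgroup it generates.

We use Stallings graphs \cite{Sta2}. Start with the Schreier graph of $E_0\backslash Q$ for a basis of $Q$, based at the vertex $E_0$. For $p\in I_1$, add a loop labelled $z_p$ at the base vertex. For $p\in I_1\setminus J$, also add an edge labelled $z_p$ from $E_0p^{-1}$ to $E_0a_p^{-1}$. Neither of these two vertices is the base vertex, so the resulting graph $\Theta$ immerses in the rose of $A$. Its fundamental group is the free product of $E_0$ with one infinite cyclic group for each added edge, and the corresponding loops read $z_p$ and $p^{-1}z_pa_p$. So our family is a basis of $H=\pi_1(\Theta)$. Moreover $H\cap Q=E_0\neq Q$, so $H$ is proper.

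Let $\Theta^{(2)}$ be the graph whose vertices are the ordered pairs of distinct vertices of $\Theta$, and whose edges are the ordered pairs of distinct edges with the same label. If $H$ were not malnormal, some nontrivial cyclically reduced word would label closed paths at two distinct vertices of $\Theta$. So it suffices to show that $\Theta^{(2)}$ is a forest.

The group $E_0$ is a free factor of $E$, and $P$ is a free factor of $Q$. By Lemma~\ref{lem:letters}, $E_0$ is therefore malnormal in $Q$. Thus $Q$ acts freely on pairs of distinct cosets, and the edges of $\Theta^{(2)}$ with labels in $Q$ form a forest. Its components correspond to the double cosets $[a]=E_0aE_0$ with $a\notin E_0$, the pair $(E_0x,E_0y)$ lying in the component $[xy^{-1}]$. Collapse each component to a point. The remaining edges are
\[[p]\longrightarrow[a_p]\qquad\text{and}\qquad[p^{-1}]\longrightarrow[a_p^{-1}],\qquad p\in I_1\setminus J.\]
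The double cosets $[p^{\pm1}]$ are pairwise distinct, as one sees by killing $J$ in $E$. So each vertex has at most one outgoing edge, and any embedded cycle would be a directed cycle. But if $[a_p^{\pm1}]=[q^{\pm1}]$ with $q\in I_1\setminus J$, then $a_p$ lies in $E$ and involves the letter $q$, so $\hgt(q)<\hgt(p)$. Hence there is no directed cycle, and $\Theta^{(2)}$ is a forest.
\end{proof}

\subsection{Relations which preserve a malnormal splitting}

Let $P'$ be a second copy of $P$, with its own letters $e'_{n,\lambda}$ and its own height function. As above, $Q=P\ast F$.

\begin{prop}\label{prop:absorb}
Consider a family of relations in $Q\ast P'$, each of the form
\[p_1p_2\cdots p_m=a_1a_2\cdots a_m,\]
where $m\ge4$ is even and may depend on the relation. Assume that:
\begin{enumerate}
\item for odd $i$, $p_i$ is a letter of $P$ and $a_i\in Q$; for even $i$, $p_i$ is a letter of $P'$ and $a_i\in P'$;
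\item $a_1=a_m=1$, and $\hgt(a_i)<\hgt(p_i)$ for all $i$;
\item each letter occurs at most once among all the left-hand sides.
\end{enumerate}
Then the quotient of $Q\ast P'$ by these relations is an amalgam $A\ast_CB$, where $A\supseteq Q$ and $B\supseteq P'$ are free, and $C$ is proper and malnormal in both.
\end{prop}

\begin{proof}
For each relation, introduce new generators $z_1,\dots,z_{m-2}$, and replace the relation by the $m-1$ relations
\[z_1=p_1^{-1},\qquad z_i=p_i^{-1}z_{i-1}a_i\quad(2\le i\le m-2),\qquad p_m=p_{m-1}^{-1}z_{m-2}a_{m-1}.\]
Eliminating the $z_i$ gives back the original relation, so the group is unchanged. Let $A$ be the free product of $Q$ with the free group on all the $z_i$ with $i$ even. Let $B$ be the free product of $P'$ with the free group on all the $z_i$ with $i$ odd.

Each new relation identifies an element of $A$ with an element of $B$. The elements of $A$ which occur are the $p_1^{-1}$, together with $z_i$ and $p_{i+1}^{-1}z_ia_{i+1}$ for $i$ even. The elements of $B$ which occur are the $p_m$, together with $z_i$ and $p_{i+1}^{-1}z_ia_{i+1}$ for $i$ odd. Each occurs exactly once. By Lemma~\ref{lem:malnormal}, these two families are bases of proper malnormal subgroups of $A$ and of $B$. The relations match the two bases bijectively, so they present the required amalgam.
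\end{proof}

\subsection{The construction}

Let $G_0=P\ast P'$, a free group of rank eight, and let $\theta_\lambda$ act on both factors simultaneously. The next lemma is where the nonamenability of $\Lambda$ is used. Its point is that each unknown involves at most one translate of $g$.

\begin{lemma}\label{lem:solve}
Let $g\in G_0$. Let $K_g$ be obtained from $G_0$ by adding generators $c_\lambda,d_\lambda$ and relations
\[\theta_\lambda(g)=c_{\lambda\alpha}\,c_\lambda^{-1}\,d_{\lambda\beta}\,d_\lambda^{-1}\qquad(\lambda\in\Lambda).\]
Then $K_g=G_0\ast F_g$ for a free group $F_g$, and each $c_\lambda$ and each $d_\lambda$ has the form $y\,\theta_\mu(g)^\varepsilon\,y'$ with $y,y'\in F_g$, $\mu\in\Lambda$ and $\varepsilon\in\{0,1\}$.
\end{lemma}

\begin{proof}
Let $\Lambda_\alpha$ be the set of reduced words which do not end with $\alpha^{\pm1}$, and define $\Lambda_\beta$ likewise. These are transversals of $\Lambda/\langle\alpha\rangle$ and $\Lambda/\langle\beta\rangle$, and $\Lambda=\Lambda_\alpha\cup\Lambda_\beta$. Put $u_\lambda=c_{\lambda\alpha}c_\lambda^{-1}$ and $u'_\lambda=d_{\lambda\beta}d_\lambda^{-1}$. For $\lambda\in\Lambda_\alpha$ and $n\ge1$, we have
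\begin{equation}\label{eq:telescope}
c_{\lambda\alpha^n}=u_{\lambda\alpha^{n-1}}\cdots u_{\lambda\alpha}u_\lambda c_\lambda,\qquad c_{\lambda\alpha^{-n}}=u_{\lambda\alpha^{-n}}^{-1}\cdots u_{\lambda\alpha^{-1}}^{-1}c_\lambda,
\end{equation}
and there are similar formulas for the $d_\lambda$. So the free group on the $c_\lambda,d_\lambda$ has a basis consisting of all the $u_\lambda$ and $u'_\lambda$, the $c_\lambda$ with $\lambda\in\Lambda_\alpha$, and the $d_\lambda$ with $\lambda\in\Lambda_\beta$.

The relations now read $\theta_\lambda(g)=u_\lambda u'_\lambda$. If $\lambda\in\Lambda_\alpha$, use this relation to eliminate $u_\lambda=\theta_\lambda(g)(u'_\lambda)^{-1}$. Otherwise $\lambda\in\Lambda_\beta$, and we eliminate $u'_\lambda=u_\lambda^{-1}\theta_\lambda(g)$. Then $K_g=G_0\ast F_g$, where $F_g$ is free on the remaining basis elements. Each coset $\lambda\langle\alpha\rangle$ contains one index at which $u$ is eliminated, namely its representative in $\Lambda_\alpha$. Each coset $\lambda\langle\beta\rangle$ contains at most one index at which $u'$ is eliminated, namely its representative in $\Lambda_\beta$. The last assertion thus follows from \eqref{eq:telescope} and its analogue for the $d_\lambda$.
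\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Write each $g\in G_0$ as $g=g_1\cdots g_r$ with $r$ odd, where $g_j\in P'$ for odd $j$ and $g_j\in P$ for even $j$. Trivial factors are allowed. Put $m=r+5$, and choose two elements $v_g,w_g\in G_0$, each of the form
\[e_{n_1,1}\,e'_{n_2,1}\cdots e_{n_{m-1},1}\,e'_{n_m,1},\]
with all indices $n_i$ larger than the heights of all the $g_j$. As $G_0$ is countable, we can make these choices so that no index is ever used twice. Define $G$ to be the quotient of $G_0$ by the relations
\[\theta_\lambda(g)=\theta_\lambda\bigl(\theta_\alpha(v_g)\,v_g^{-1}\,\theta_\beta(w_g)\,w_g^{-1}\bigr)\qquad(g\in G_0,\ \lambda\in\Lambda).\]
The group $G$ is $8$-generated. The set of relations is $\Lambda$-invariant, so $\theta_\alpha$ and $\theta_\beta$ induce automorphisms $\varphi$ and $\psi$ of $G$. The relations with $\lambda=1$ give Assertion~(2).

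\medskip
We now prove Assertion~(1). Add generators $c_{g,\lambda},d_{g,\lambda}$ to the presentation, with the defining relations
\begin{equation}\label{eq:def}
\theta_\lambda(v_g)=c_{g,\lambda},\qquad\theta_\lambda(w_g)=d_{g,\lambda}.
\end{equation}
For each $g$, the original relations become those of Lemma~\ref{lem:solve}. Let $F$ be the free product of all the groups $F_g$, and let $Q=P\ast F$. Then $G$ is the quotient of $G_0\ast F=Q\ast P'$ by the relations \eqref{eq:def}.

By Lemma~\ref{lem:solve}, each right-hand side in \eqref{eq:def} can be written as a product of $m=r+5$ factors, lying alternately in $Q$ and in $P'$:
\[1\cdot1\cdot y\cdot\theta_\mu(g_1)^\varepsilon\cdots\theta_\mu(g_r)^\varepsilon\cdot y'\cdot1.\]
The height of each factor is $0$ or is one of the numbers $\hgt(g_j)$. The corresponding left-hand side is $e_{n_1,\lambda}e'_{n_2,\lambda}\cdots e'_{n_m,\lambda}$, and its letters have larger heights. A letter occurs at most once among the left-hand sides: its first index determines the word $v_g$ or $w_g$ and the position in it, and its second index determines $\lambda$.

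Proposition~\ref{prop:absorb} therefore applies, and $G=A\ast_CB$ is an amalgam of the required form. By malnormality, two distinct adjacent edges of its Bass--Serre tree have trivial common stabiliser. As $G$ contains $P$, it is not virtually cyclic. By (A4) and (A2), it is acylindrically hyperbolic.

\medskip
Finally, let $q$ be a homogeneous quasimorphism on $G$, of defect $D$, which is invariant under $\varphi$ and $\psi$. Assertion~(2) gives $|q(g)|\le3D$ for all $g\in G$, so $q=0$ by homogeneity. Fournier-Facio and Wade proved that if $\Inn(G)$ is infinite and $\Aut(G)$ is acylindrically hyperbolic, then the space of $\Aut(G)$-invariant homogeneous quasimorphisms on $G$ is infinite-dimensional \cite[Theorem~E]{FFW}. Here $\Inn(G)$ is infinite, since $G$ contains a nonabelian free group. So $\Aut(G)$ is not acylindrically hyperbolic, which proves Assertion~(3).
\end{proof}

\end{document}
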